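\documentclass[12pt,leqno]{article}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\A}{{\mathbf A}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cR}{{\cal R}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\vir}{{\rm vir}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dimtot}{dim\,tot}

\begin{document}

\title{Behrend's formula in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the virtual count of a projective d-critical locus in odd characteristic is the Euler characteristic of its exponential vanishing cycles. This replaces Behrend's weighted Euler characteristic formula, which fails in positive characteristic. It is deduced from a rational equivalence between the obstruction cone and a characteristic cycle.
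\end{abstract}

Over the complex numbers, the degree of the virtual class of a projective scheme with a symmetric obstruction theory is a weighted Euler characteristic, by a theorem of Behrend \cite{Be}. This allows one to compute Donaldson--Thomas invariants by stratifications. For an oriented d-critical locus \cite{Jo}, the same number is the Euler characteristic of a perverse sheaf glued from vanishing cycles \cite{BBDJS}. The theory is extended to algebraically closed fields of characteristic $0$ in \cite{Bu}.

Behrend's proof rests on the fact that the obstruction cone is Lagrangian. In characteristic $p$ this is false, and Example \ref{ex} shows that no weight depending only on the local structure of the scheme gives the virtual count. Critical charts in characteristic $p>2$ are constructed by Fu \cite{Fu} with a view to Donaldson--Thomas theory, but to our knowledge no substitute for Behrend's formula was known.

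We give one in Theorem \ref{thmB}, for every projective d-critical locus $X$ in characteristic $p>2$. To a critical chart $(U,f)$ we attach the perverse sheaf $\cP_f$ of nearby cycles at $\hbar=0$ of the Artin--Schreier sheaf $\cL(f/\hbar)[\dim U]$. If $X=\coprod_jS_j$ is any finite partition into locally closed subsets contained in charts $(U_j,f_j)$, then
$$\deg\,[X]^{\vir}=\sum_j\chi_c(S_j,\cP_{f_j}).$$
Neither an orientation nor a lifting to characteristic $0$ is required. The formula follows from Saito's index formula and from Theorem \ref{thmC}, which states that the obstruction cone is rationally equivalent to the characteristic cycle of the sheaves $\cP_f$. In characteristic $0$ the corresponding cycles are equal \cite{Gi}. In characteristic $p$ even their images in $X$ can have different dimensions. We take the d-critical structure as given, and we do not treat $p=2$.

The rational equivalence is obtained as follows. For a perverse sheaf $\cF$ over a valued field and for a scale $|\tau|>1$, we define in Section \ref{scc} a cycle $CC_\tau\cF$ on the cotangent bundle, in general not conical. It is characterized by a Milnor formula for the nearby cycles of $\cF\otimes\cL(\tau g)$. As the scale grows, these cycles form a finite chain of rational equivalences. For $\cF=\cL(f/\hbar)[\dim U]$, the chain starts at the characteristic cycle of $\cP_f$ and ends at the normal cone of the critical locus. In Section \ref{sdc} we show that the chain does not depend on the chart, so that it is defined globally.

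For a single function, related formulas are the conductor formula of Saito \cite{Sa3} and the Milnor formulas of Yang--Zhao \cite{YZ} and Bao--Xiong--Yang \cite{BXY}. They do not apply to a scheme that is only locally a critical locus. Artin--Schreier twists at varying scales go back to Laumon \cite{La} and Abbes--Saito \cite{AS}. Other constructions of the conical characteristic cycle are studied in \cite{Ab}, \cite{Sa4}, \cite{SXY}. The Thom--Sebastiani theorem and nearby cycles over general bases \cite{Il}, \cite{Or} were applied to characteristic cycles in \cite{Sa2}. The proof of Lemma \ref{lmjet} combines these two tools with a phase function familiar from the theory of Fourier integral operators \cite{Ho}.

\section{Nearby cycles over valuation rings}\label{snc}

Let $k$ be an algebraically closed field of characteristic $p>2$. Let $\Lambda$ be a finite field of characteristic $\ell\neq p$ with a non-trivial character ${\mathbf F}_p\to\Lambda^\times$, and let $\cL(h)$ denote the Artin--Schreier sheaf of a function $h$. Apart from localizations, schemes are separated and of finite presentation over their base, and smooth schemes are equidimensional. Complexes are bounded constructible complexes of $\Lambda$-modules. We omit Tate twists.

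Let $Y$ be smooth of dimension $N$ over an algebraically closed field. If $A$ is an $N$-cycle on $T^*Y$ and $\omega$ is a section meeting its support in a finite set, then $(A,\omega)$ denotes the intersection. We regard it as a $0$-cycle on $Y$, or as a function on the closed points. For a complex $\cG$ on $Y$, the singular support $SS\cG\subset T^*Y$ has dimension $N$ \cite{Bei}. The characteristic cycle $CC\cG$ is supported on it and satisfies
\begin{equation}
-\dimtot\phi_y(\cG,g)=(CC\cG,dg)_y
\label{eqMil}
\end{equation}
for all closed points $y$, if $dg$ meets $SS\cG$ in a finite set \cite[Theorems 5.9 and 5.18]{Sa1}. Its formation is \'etale local and commutes with extensions of the algebraically closed base field, and $CC(\Lambda[N])$ is the $0$-section.

By a \emph{valued field} we mean an algebraically closed extension $K$ of $k$ with a valuation ring $O\supset k$ of arbitrary rank. We write $\fm$, $\kappa$ and $\Gamma=|K^\times|$ for the maximal ideal, the residue field and the value group. For a valued extension $K'$ we write $O',\fm',\kappa'$, and so on. A bar denotes reduction.

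For a scheme $Y$ over $O$ with fibers $j\colon Y_K\to Y$ and $i\colon Y_\kappa\to Y$, set $\Psi=i^*Rj_*$. The functor $Rj_*$ is an equivalence onto the complexes universally locally acyclic over $O$ \cite[Theorem 4.1]{HS}. We use the following consequences.

\begin{itemize}
\item[($\Psi$1)] The functor $\Psi$ preserves constructibility and perversity. It commutes with extensions of valued fields, smooth pull-backs, proper direct images, tensor products with lisse sheaves on $Y$, and external products.
\item[($\Psi$2)] If $O_1\subset O$ is the inverse image of a valuation ring of $\kappa$ and $Y$ is defined over $O_1$, then $\Psi$ for $O_1$ is the composition of the two functors $\Psi$.
\item[($\Psi$3)] If $Y$ and $\cH$ are defined over a subfield of $O$, then $\Psi\cH$ is the pull-back of $\cH$ to $Y_\kappa$.
\end{itemize}
For perversity, see \cite[Lemma 6.3]{HS} in rank one. The general case is reduced to finite rank by descending to a subfield, and then to rank one by ($\Psi$2).

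We also need nearby cycles over general bases. Let $Y\to S$ be a morphism of finite type of noetherian schemes and $\cH$ a complex on $Y$. Let $\varphi\colon Y_{(y)}\to S_{(s)}$ run through the induced morphisms of strict localizations. After a modification of $S$, the formation of the complexes $R\varphi_*\cH$ commutes with every base change \cite[Th\'eor\`eme 2.1]{Or}. If $S$ is a smooth curve, no modification is necessary.

\begin{lm}\label{lmsp}
Let $K$ be a valued field and $\tau\in K\smallsetminus O$.

{\rm 1.} If $g\colon Y\to\A^1_O$ is smooth, then $\Psi\cL(\tau g)=0$.

{\rm 2.} Assume that $\kappa$ is lifted to a subfield of $O$. For a complex $\cG$ and a function $g$ on a scheme $Y$ over $\kappa$, and for $y\in Y(\kappa)$, we have
\begin{equation}
\chi\bigl(\Psi(\cG\otimes\cL(\tau g))_y\bigr)=-\dimtot\phi_y(\cG,g).
\label{eqsp}
\end{equation}

{\rm 3.} For a non-degenerate quadratic form $q$ on $\A^n_k$, the complex $\Psi\cL(\tau q)$ is $\Lambda[-n]$ supported at the origin.
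\end{lm}

\begin{proof}
1. We may assume that $g$ is the coordinate $z$ of $\A^1$. Set $\theta=\tau^{-1/p}\in\fm$. The Artin--Schreier covering of $\tau z$ has the model $\pi\colon\A^1_O\to\A^1_O$ given by $z=w^p-\theta^{p-1}w$. This morphism is finite, and radicial on the closed fiber. Hence $\Psi\pi_*\Lambda=\Lambda$, and the non-trivial characters contribute $0$.

2. We may assume that $K$ is algebraic over $\kappa(\tau)$ and that $g(y)=0$. Let $\cK=R\varphi_*\cG$ on $\A^1_{(0)}$, where $\varphi\colon Y_{(y)}\to\A^1_{(0)}$ is induced by $g$. By base change and the projection formula, the stalk in (\ref{eqsp}) is $\Psi(\cK\otimes\cL(\tau z))_0$.

A sheaf supported at $0$ contributes its dimension to the Euler characteristic of this stalk. The extension by zero of a Galois representation $V$ contributes $-(\dim V+{\rm Sw}\,V)$, by the rank formula for the local Fourier transform \cite[Th\'eor\`eme 2.4.3]{La}. That formula is stated for $\ell$-adic coefficients and passes to $\Lambda$ by Brauer lifting. The total is $\dim\cK_0-\dimtot\cK_{\bar\eta}$, where $\bar\eta$ is the geometric generic point. This is the right hand side of (\ref{eqsp}).

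3. By the K\"unneth formula in ($\Psi$1), we may assume $q=z^2$ and $K$ algebraic over $k(\tau)$. The perverse sheaf $\Psi\cL(\tau q)[1]$ is supported at $0$ by 1 and has dimension one by 2.
\end{proof}

The next two lemmas use the following construction. Let $Y$ be a scheme over $\PP^1_O$ and $\cH$ a complex on $Y_K$. Choose a finitely generated $k$-subalgebra $O_0\subset O$, a model $Y_0\to\PP^1_{O_0}$, and a complex on $Y_0$ inducing $\cH$. Let $B\to\PP^1_{O_0}$ be a normal modification over which the nearby cycles commute with base change. It is an isomorphism over the fraction field of $O_0$.

For a valued extension $K'$, a point $\beta\in\PP^1(O')$ therefore lifts uniquely to $B(O')$. Let $b$ be the reduction of the lifting, $Y_\beta$ the fiber over $O'$, and $\cH_\beta$ the pull-back of $\cH$ to the generic fiber of $Y_\beta$. For $y\in Y_\beta(\kappa')$, base change gives
\begin{equation}
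\Psi(\cH_\beta)_y=(R\varphi_*\cH)_\beta .
\label{eqbc}
\end{equation}
Here $\varphi$ is the strict localization of $Y_0\times_{\PP^1}B\to B$ at $(y,b)$, and the stalk on the right is taken at $\Spec K'\to B_{(b)}$. The same holds with $B_O=B\otimes_{O_0}O$ in place of $B$.

\begin{lm}\label{lmFub}
Let $Y$ be a scheme over $\A^n_O$, let $y\in Y(\kappa)$ be a point above $0$, and let $\cH$ be a complex on $Y_K$. Assume that $\Psi(\cH_\beta)_y=0$ for every valued extension $K'$ and every $\beta\in\A^n(O')$ with coordinates in $\fm'$. Then $\Psi(\cH)_y=0$.
\end{lm}

\begin{proof}
By induction on $n$, applied to the fibers over $\A^{n-1}$, we may assume $n=1$. The morphism $B_O\to\PP^1_O$ is proper and is an isomorphism over $K$. By proper base change, it is enough to show that $\Psi\cH$, formed on $Y\times_{\PP^1}B_O$, vanishes at $(y,b)$ for every $b\in B(\kappa)$ above $0$.

Let $T$ be the strict localization of $B_O$ at $b$. The stalk in question is $R\Gamma(T_K,R\varphi_*\cH)$. A geometric point $\Spec K'\to T_K$ extends to a local morphism $\Spec O'\to T$ for some valuation ring $O'$ of $K'$. Then $K'$ is a valued extension of $K$, and the resulting point $\beta\in\A^1(O')$ lies in $\fm'$. Thus $R\varphi_*\cH$ vanishes on $T_K$ by (\ref{eqbc}).
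\end{proof}

Let $Y$ be a scheme over $O$ and let $\cH$ be a complex on $Y_K\times{\mathbf G}_m$, where ${\mathbf G}_m$ has the coordinate $t$. For $r\in\Gamma$, write $t=\tau c$ with $\tau\in K$ and $|\tau|=r$. Let $K_r$ be an algebraic closure of $K(t)$, with a valuation extending the Gauss valuation for which $|t|=r$. Its residue field is an algebraic closure of $\kappa(c)$. Write $\Psi_r\cH$ for the nearby cycles of the pull-back of $\cH$ to $Y_{K_r}$.

By composing with places above $c=0$ and $c=\infty$, we obtain valued fields $K_{r-}$ and $K_{r+}$ with residue field $\kappa$. In them, $|t|$ is infinitesimally smaller and larger than $r$, respectively. Similarly, $K_{0+}$ is defined by composing the $t$-adic valuation with that of $K$. Let
$$\chi_{r-},\ \chi_{r+},\ \chi_{0+}\colon Y(\kappa)\to{\mathbf Z}$$
be the Euler characteristics of the stalks of the corresponding nearby cycles. If $\Psi_r\cH$ is perverse with finite support, it defines a $0$-cycle. By ($\Psi$2), the functions $\chi_{r-}$ and $\chi_{r+}$ are then the specializations of this $0$-cycle at $c=0$ and $c=\infty$. Points with no limit in $Y_\kappa$ are discarded.

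\begin{lm}\label{lmseg}
There exists a finite subset $E\subset\Gamma$ with the following property. If $r\in\Gamma\cup\{0\}$ and $s\in\Gamma$ satisfy $r<s$, and no element of $E$ lies strictly between them, then $\chi_{r+}=\chi_{s-}$.
\end{lm}

\begin{proof}
The downward closed subsets $D\subset\Gamma$ form a closed subspace of the compact space $\{0,1\}^\Gamma$. Since $\Gamma$ is divisible, each $D$ defines a valuation on $K(t)$ with residue field $\kappa$: we require that $|t|\notin\Gamma$ and that $D$ be the set of elements smaller than $|t|$. Extend it to an algebraic closure and define $\chi_D$ as above. The functions $\chi_{r+}$ and $\chi_{s-}$ correspond to $D=\{\gamma\leqq r\}$ and $D=\{\gamma<s\}$. By compactness, it is enough to show that $D\mapsto\chi_D$ is locally constant.

Extend $\cH$ by zero to $Y_K\times\PP^1$ and take $B$ as above. Let $b_D\in B(\kappa)$ be the reduction of the point $t$. The strict localization $B_{(b_D)}$ is irreducible since $B$ is normal, and $t$ lies above its generic point. By (\ref{eqbc}), the function $\chi_D$ depends only on $b_D$.

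Take an affine open neighborhood $\Spec O_0[a_1,\ldots,a_m]\subset B$ of $b_D$, with $a_i\in K(t)$, and let $\lambda_i\in O$ lift the residues of the $a_i$. Then $b_{D'}=b_D$ if and only if $|a_i-\lambda_i|_{D'}<1$ for all $i$. These inequalities depend only on the intersection of $D'$ with a finite subset of $\Gamma$.
\end{proof}

\section{Characteristic cycles at a given scale}\label{scc}

In this section, $K$ is a valued field with residue field $k$. Let $M$ be a smooth scheme over $O$ of relative dimension $N$, let $\cF$ be a perverse sheaf on $M_K$, and let $\tau\in K\smallsetminus O$.

A \emph{test function} is a function $g$ on a scheme $U$ \'etale over $M_{O'}$, for some valued extension $K'$. It defines a perverse sheaf
$$\cR(g)=\Psi(\cF\otimes\cL(\tau g))$$
on $U_{\kappa'}$, which does not change if a constant is added to $g$. If its support is finite, we set $z(g)=\sum_x\dim\cR(g)_x\cdot[x]$.

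\begin{lm}\label{lmjet}
Let $g$ be a test function on $U$ over $O'$, and let $u_1,\ldots,u_N$ be \'etale coordinates at a point $x\in U(\kappa')$. Assume that
$$\cR\Bigl(g+\sum_i\xi_iu_i\Bigr)_x=0$$
for every valued extension $K''$ of $K'$ and all $\xi_1,\ldots,\xi_N\in\fm''$. Then $\cR(g')_x=0$ for every test function $g'$, defined on an \'etale neighborhood of $x$ over an extension of $K'$, such that $d\bar g'(x)=d\bar g(x)$.
\end{lm}

\begin{proof}
After extending $K'$ and replacing $U$ by an \'etale neighborhood, we may write $g'=g+h$ with $d\bar h(x)=0$. We may also assume $\bar u_i(x)=0$. On $U\times U\times\A^N$, with points written $(a,b,\xi)$, consider
$$\Phi=h(b)+\sum_i\xi_i\bigl(u_i(a)-u_i(b)\bigr),\qquad
\cH={\rm pr}_1^*\bigl(\cF\otimes\cL(\tau g)\bigr)\otimes\cL(\tau\Phi).$$
We compute the stalk of $\Psi\cH$ at $y=(x,x,0)$ in two ways.

Near $(x,x)$, the functions $u_i(a)-u_i(b)$ generate the ideal of the diagonal. So we can write $h(a)-h(b)=\sum_iH_i\cdot(u_i(a)-u_i(b))$, and $\bar H_i(x,x)=0$ since $d\bar h(x)=0$. Thus
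$$\Phi=h(a)+\sum_i(\xi_i-H_i)\bigl(u_i(a)-u_i(b)\bigr).$$
The morphism $(a,\,u(a)-u(b),\,\xi-H)$ to $U\times\A^{2N}$ is \'etale at $y$ and maps it to $(x,0)$. By the K\"unneth formula and Lemma \ref{lmsp}.3, we obtain $\Psi(\cH)_y\simeq\cR(g')_x[-2N]$.

Next consider the morphism $(u(b),\xi)$ to $\A^{2N}$. Its fiber over a point with coordinates in $\fm''$ is isomorphic to $U_{O''}$ near $y$. On this fiber, $\Phi$ equals $\sum_i\xi_iu_i$ up to a constant. Hence the assumption and Lemma \ref{lmFub} give $\Psi(\cH)_y=0$.
\end{proof}

Let $U$ be affine and \'etale over $M$. We call a family $g_1,\ldots,g_m$ of functions on $U$ \emph{separating} if the reductions span ${\cal O}_{U_k,x}/\fm_x^3$ for every $x\in U(k)$. Such families exist, and they remain separating after \'etale pull-back and after adding functions. A \emph{generic combination} is a test function $g=\sum_ic_ig_i$, with $c_i\in O'$, such that $\bar c_1,\ldots,\bar c_m$ are algebraically independent over $k$. The family defines a surjection of vector bundles
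$$e\colon U_k\times\A^m\to T^*U_k,\qquad (x,\bar c)\mapsto\sum_i\bar c_i\,d\bar g_i(x).$$

The valuation on $K(c_1,\ldots,c_m)$ is the Gauss valuation. Its extensions to an algebraic closure are conjugate, and the decomposition group maps onto the automorphism group of the residue extension. This gives the following fact.

\begin{itemize}
\item[($*$)] Let $g,g'$ be generic combinations with coefficients $c,c'$. Every $k$-isomorphism between the algebraic closures of $k(\bar c)$ and $k(\bar c')$ sending $\bar c$ to $\bar c'$ lifts to a $K$-isomorphism between the valued algebraic closures of $K(c)$ and $K(c')$ sending $c$ to $c'$. Hence it carries $\cR(g)$ to $\cR(g')$.
\end{itemize}
In particular, $\cR(g)$ depends up to isomorphism only on the residues $\bar c$.

\begin{lm}\label{lmgen}
Let $g$ be a generic combination of a separating family on $U$.

{\rm 1.} The support of $\cR(g)$ is finite. If $x$ lies outside it, then $\cR(g')_x=0$ for every test function $g'$ with $d\bar g'(x)=d\bar g(x)$.

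{\rm 2.} For an irreducible closed subset $S\subset T^*U_k$ of dimension $N$, the morphism $e^{-1}(S)\to\A^m$ is dominant and generically \'etale. The section $d\bar g$ meets $S$ transversally in a non-empty finite set. An $N$-cycle $A$ on $T^*U_k$ is determined by $(A,d\bar g)$.
\end{lm}

\begin{proof}
1. For $\eta\in k$, the generic combination $g+\eta\tau^{-1}g_i$ has the same residues as $g$. Therefore
$$\cR(g)\simeq\cR(g+\eta\tau^{-1}g_i)\simeq\cR(g)\otimes\cL(\eta\bar g_i).$$
Suppose that the support is infinite. Then some cohomology sheaf of $\cR(g)$ restricts to a non-zero lisse sheaf $\cG$ on a smooth connected curve, and some $\bar g_i$ is non-constant on this curve. The image of its fundamental group in that of $\A^1$ is open. So the sheaves $\cL(\eta\bar g_i)$ on the curve have infinitely many isomorphism classes. But each of them embeds in ${\cal E}nd(\cG)$, a contradiction.

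For the second assertion, choose \'etale coordinates $u_1,\ldots,u_N$ at $x$ among the $g_i$. If $\xi_i\in\fm''$, then $g+\sum_i\xi_iu_i$ is a generic combination with the same residues as $g$. Hence Lemma \ref{lmjet} applies.

2. We argue as in Beilinson's proof of the integrality of characteristic cycles \cite{Sa1}. Let $T$ be the tangent space of $S$ at a smooth closed point $(x,\omega)$. It is an $N$-dimensional subspace of the symplectic tangent space of $T^*U_k$, and it has a Lagrangian complement. Indeed, write $T=T_0\oplus T_1$ and $T^\perp=T_0\oplus T_2$ with $T_0=T\cap T^\perp$. Take the sum of the graph of an anti-isometry $T_1\to T_2$ and a Lagrangian complement of $T_0$ in $(T_1\oplus T_2)^\perp$.

Since the Lagrangian Grassmannian is irreducible, some Lagrangian complement is also transversal to the fiber $T^*_xU_k$. In coordinates, it is the graph of a symmetric matrix. As $p\neq2$ and the family is separating, there is a $k$-linear combination of the $\bar g_i$ with differential $\omega$ at $x$ and with this matrix as its Hessian. At the corresponding point, $e^{-1}(S)\to\A^m$ is \'etale.

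The remaining assertions follow, because the inverse image under $e$ of a closed subset of dimension $<N$ has dimension $<m$.
\end{proof}

\begin{thm}\label{thmcc}
There exists a unique $N$-cycle $CC_\tau\cF$ on $T^*M_k$ such that
\begin{equation}
z(g)=(CC_\tau\cF,d\bar g)
\label{eqcc}
\end{equation}
for every affine $U$ \'etale over $M$ and every generic combination $g$ of a separating family on $U$. This cycle is effective.
\end{thm}

\begin{proof}
Uniqueness follows from Lemma \ref{lmgen}.2.

First fix $U$ and a separating family. By ($*$) and Lemma \ref{lmgen}.1, there are finitely many distinct irreducible closed subsets $Z_j\subset U_k\times\A^m$, of dimension $m$ and dominating $\A^m$, and integers $n_j>0$ with the following property. For every generic combination $g$, the dimension of $\cR(g)_x$ is $n_j$ if $(x,\bar c)\in Z_j$, and is $0$ if $(x,\bar c)$ lies in no $Z_j$.

Let $S_j$ be the closure of $e(Z_j)$. We claim that $Z_j=e^{-1}(S_j)$. Take a generic combination $g$ and a point $(x,\bar c)\in Z_j$. It lies above the generic point of $Z_j$. Over a valued extension, choose $c'$ such that $(x,\bar c')$ is a generic point of the fiber of $e$ through $(x,\bar c)$. Then $(x,\bar c')$ lies above the generic point of $e^{-1}(S_j)$. This set contains $Z_j$ and so dominates $\A^m$. Thus $g'=\sum_ic'_ig_i$ is a generic combination with $d\bar g'(x)=d\bar g(x)$.

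Since $\cR(g)_x\neq0$, Lemma \ref{lmgen}.1 applied to $g'$ shows that $\cR(g')_x\neq0$. Hence $\dim e^{-1}(S_j)=m$, which proves the claim and shows that $\dim S_j=N$. By Lemma \ref{lmgen}.2, the cycle $A=\sum_jn_jS_j$ satisfies $z(g)=(A,d\bar g)$ for all generic combinations of this family.

Next we show that $A$ is independent of the family. It is enough to compare it with the cycle $A'$ of a larger family. Let $g$ be a generic combination of the smaller family, defined over $K'$. Let $h$ be a combination of the larger family, defined over $K''$, whose coefficients have residues algebraically independent over $\kappa'$. We apply Lemma \ref{lmseg} over $K''$ to
$$\cH=\cF\otimes\cL\bigl(\tau(g+th)\bigr).$$

For $0<r<1$, the test function $g+th$ over $K''_r$ has reduction $\bar g$. By Lemma \ref{lmgen}.1, the support of $\Psi_r\cH$ is contained in that of $\cR(g)$. The latter is a finite set independent of the parameter $c$, so $\chi_{r-}=\chi_{r+}$. Lemma \ref{lmseg} now gives $\chi_{0+}=\chi_{1-}$.

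By ($\Psi$1)--($\Psi$3), we have $\chi_{0+}=z(g)=(A,d\bar g)$. For $r=1$, the test function $g+ch$ is a generic combination of the larger family, so $\Psi_1\cH$ has the $0$-cycle $(A',d\bar g+c\,d\bar h)$. The section $d\bar g$ meets the support of $A'$ in a finite set by Lemma \ref{lmgen}.2. Since proper intersections commute with specialization, we get $\chi_{1-}=(A',d\bar g)$. Therefore $A=A'$.

Finally, separating families and the $0$-cycles $z(g)$ are compatible with \'etale pull-back. Hence so are the cycles $A$, and they glue on $T^*M_k$.
\end{proof}

\begin{pr}\label{prcc}
{\rm 1.} The formation of $CC_\tau\cF$ commutes with \'etale pull-back.

{\rm 2.} For a function $h$ on $M$, the cycle $CC_\tau(\cF\otimes\cL(\tau h))$ is the translate of $CC_\tau\cF$ by $-d\bar h$.

{\rm 3.} If $M$ and $\cF$ are defined over $k$, then $CC_\tau\cF=CC\cF$.
\end{pr}

\begin{proof}
Assertion 1 is clear from (\ref{eqcc}). For 2, take a separating family containing $h$. If $g$ is a generic combination, so is $g+h$, and we apply (\ref{eqcc}) to both.

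For 3, take a family defined over $k$, and let $K'$ be algebraic over $K(c_1,\ldots,c_m)$. The algebraic closure of $k(c_1,\ldots,c_m)$ lifts $\kappa'$ to $O'$. Then (\ref{eqsp}) and (\ref{eqMil}) give $z(g)=(CC\cF,d\bar g)$.
\end{proof}

For an $N$-cycle $A$ on $T^*M_k$, the cycles $c^{-1}A$ obtained by scaling the fibers form a family over ${\mathbf G}_m$. Take its closure in $T^*M_k\times\PP^1$, and let $A^0$ and $A^\infty$ be the fibers at $c=0$ and $c=\infty$. Their formation is \'etale local on $M_k$. If $A$ lies above a closed subscheme $Z\subset M_k$, then
\begin{equation}
[A^0]=[A]=[A^\infty]\quad\text{in }CH_N(T^*M_k\times_{M_k}Z).
\label{eqrat}
\end{equation}

\begin{thm}\label{thmch}
There exists a finite subset $E\subset\Gamma$ with the following property. Let $\tau_1,\ldots,\tau_n\in K$ satisfy $1<|\tau_1|<\cdots<|\tau_n|$, and assume that every $r\in E$ with $1<r<|\tau_n|$ is one of the $|\tau_i|$. Then
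\begin{equation}
CC(\Psi\cF)=(CC_{\tau_1}\cF)^0,\qquad
(CC_{\tau_i}\cF)^\infty=(CC_{\tau_{i+1}}\cF)^0\quad(1\leqq i<n).
\label{eqch}
\end{equation}
\end{thm}

\begin{proof}
We may assume that $M$ is affine. Let $g$ be a generic combination of a separating family, with $K'$ algebraic over $K(c_1,\ldots,c_m)$, so that the value group of $K'$ is $\Gamma$. Let $E$ be given by Lemma \ref{lmseg} over $K'$ for $\cH=\cF\otimes\cL(tg)$.

Let $r=|\tau|>1$ and $t=\tau c$, and set $A=CC_\tau\cF$. Since $cg$ is a generic combination, $\Psi_r\cH$ has finite support, with $0$-cycle
$$(A,c\,d\bar g)=(c^{-1}A,d\bar g).$$
The cycles $A^0$ and $A^\infty$ are defined over $k$, so $d\bar g$ meets their supports in finite sets. Specializing, we obtain $\chi_{r-}=(A^0,d\bar g)$ and $\chi_{r+}=(A^\infty,d\bar g)$.

For $r=1$, we have $\Psi_1\cH=\Psi\cF\otimes\cL(c\bar g)$. The section $d\bar g$ meets $SS(\Psi\cF)$ in a finite set. By ($\Psi$2), (\ref{eqsp}) and (\ref{eqMil}), we obtain $\chi_{1+}=(CC(\Psi\cF),d\bar g)$.

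By Lemma \ref{lmseg}, the two sides of each equality in (\ref{eqch}) have the same intersection with $d\bar g$. Hence they are equal by Lemma \ref{lmgen}.2.
\end{proof}

\section{d-critical loci}\label{sdc}

Let $X$ be a scheme of finite type over $k$. A \emph{critical chart} $(U,f)$ consists of a smooth scheme $U$, a function $f$ on $U$, and an isomorphism of an open subscheme of $X$ with the zero scheme of $df$. Two charts $(U,f)$ and $(U',f')$ are \emph{compatible} if, near each common point of $X$, we have $f-f'\in J^2$, where $J$ is the ideal of $X$ embedded diagonally in $U\times U'$. This says that $f$ and $f'$ define the same section of Joyce's sheaf ${\cal S}_X$ \cite{Jo}. The condition is \'etale local and is an equivalence relation on the charts at a point. A chart is compatible with its stabilization $(U\times\A^r,f+z_1^2+\cdots+z_r^2)$.

A \emph{d-critical locus} is a scheme $X$ with a covering by pairwise compatible charts. Its charts are all those compatible with the covering. We do not need the usual normalization that $f$ vanishes on $X_{\rm red}$.

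From now on, $K$ is an algebraic closure of $k(\hbar)$, with a valuation such that $|\hbar|<1$. For a chart $(U,f)$, we define the \emph{exponential vanishing cycles} by
\begin{equation}
\cP_f=\Psi\bigl(\cL(f/\hbar)[\dim U]\bigr).
\label{eqP}
\end{equation}
This is a perverse sheaf, supported on $X$ by Lemma \ref{lmsp}.1. By the K\"unneth formula and Lemma \ref{lmsp}.3, it is unchanged by stabilization.

The comparison of charts is due to Joyce \cite{Jo}; see also \cite{BBDJS}. We prove the version needed here, which includes non-closed points. Let $x$ be a point of $X$ and let $L$ be a separable algebraic extension of $k(x)$ having no quadratic extension. For a scheme $V$ containing $x$, let $V^L$ denote the limit of the \'etale neighborhoods of $\Spec L\to V$. It is henselian local with residue field $L$.

\begin{lm}\label{lmloc}
Let $(U,f)$ be a chart at $x$ and set $n=\dim\Omega^1_X\otimes k(x)$.

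{\rm 1.} There exist a smooth subscheme $U_0\subset U$ of dimension $n$, containing $X$ near $x$, and an isomorphism $U^L\simeq(U_0\times\A^r)^L$ which is the identity on $U_0^L$ and under which $f=f|_{U_0}+z_1^2+\cdots+z_r^2$.

{\rm 2.} If $(U',f')$ is a compatible chart at $x$ with $\dim U'=\dim U$, there exists an isomorphism $U^L\to U'^L$ which is the identity on $X^L$ and pulls $f'$ back to $f$.

{\rm 3.} For any compatible chart $(U',f')$ at $x$, the pull-backs of $\cP_f$ and $\cP_{f'}$ to $X^L$ are isomorphic.
\end{lm}

\begin{proof}
1. Choose functions $u_1,\ldots,u_n$ on $X$ whose differentials form a basis of $\Omega^1_X\otimes k(x)$. Lift them to $U$, and complete them to \'etale coordinates by functions $w_1,\ldots,w_r$ vanishing on $X$. The image of the Hessian of $f$ at $x$ is the kernel of $\Omega^1_U\otimes k(x)\to\Omega^1_X\otimes k(x)$, which is spanned by the $dw_i$. So the Hessian is a non-degenerate form in the $dw_i$ alone.

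It follows that the subscheme $U_0$ defined by $\partial f/\partial w_i=0$ for all $i$ is \'etale over $\A^n$ near $x$. The map $u$ induces a retraction $U^L\to U_0^L$, by which we regard $f_0=f|_{U_0}$ as a function on $U^L$. The differential of $f$ relative to $\A^n$ vanishes along $U_0$. Hence $f-f_0=\sum q_{ij}w'_iw'_j$, where $w'_i=\partial f/\partial w_i$ and $(q_{ij})$ is symmetric and invertible. We diagonalize this matrix and extract square roots, which is possible by the assumption on $L$.

2. Apply 1 to both charts with the same functions $u_i$ on $X$. Then $u$ identifies $U_0^L$ with $U_0'^L$, compatibly with $X^L$. So we may assume $U^L=U'^L$ and $\dim U=n$. The Hessian of $f$ then vanishes at $x$.

Let $v$ be the column vector $(\partial f/\partial u_i)$, whose entries generate the ideal of $X$. By compatibility, $f'=f+{}^tv\,H\,v$ for a symmetric matrix $H$. On the henselization of $U^L\times\A^n$, write
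$$f(u+y)=f(u)+{}^ty\,v+{}^ty\,Q(y)\,y,$$
where $Q(y)$ is symmetric with entries in the maximal ideal. Consider the equation
$$G+G\,Q(Gv)\,G=H$$
for a symmetric matrix $G$. Modulo the maximal ideal of $U^L$, it reads $G=H$. So it has a solution by Hensel's lemma. The substitution $u\mapsto u+Gv$ is the identity on $X^L$ and is \'etale because $dv=0$ at $x$. It is therefore an automorphism of $U^L$, and it pulls $f$ back to $f'$.

3. After a stabilization, the two charts have the same dimension, and we apply 2.
\end{proof}

Let $X$ be a d-critical locus embedded as a closed subscheme in a smooth $k$-scheme $M$ of dimension $N$. A \emph{potential} is a function $f$ on an affine scheme $M'$ \'etale over $M$ such that the zero scheme of $df$ is $X'=X\times_MM'$ and $f$ is compatible with the charts of $X$.

Potentials exist near every closed point $x\in X$. Indeed, the chart $(U_0\times\A^{N-n},f_0+\sum z_i^2)$ given by Lemma \ref{lmloc}.1 has dimension $N$. Lift the $u_i$ to $M$ and complete them to \'etale coordinates by functions vanishing on $X$. These coordinates identify the henselization of $M$ with that of the chart, compatibly with $X$.

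\begin{pr}\label{prglue}
Assume $1<|\tau|<|\hbar|^{-1}$. There exists a unique $N$-cycle $A_\tau$ on $T^*M$ lying above $X$ whose pull-back to $T^*M'$ is $CC_\tau(\cL(f/\hbar)[N])$ for every potential $(M',f)$.
\end{pr}

\begin{proof}
Set $\varepsilon=\tau\hbar\in\fm$. For a potential $(M',f)$, write $\cF=\cL(f/\hbar)[N]$ and $A_f=CC_\tau\cF$. For a test function $g$, the function $f+\varepsilon g$ is smooth at the points of the closed fiber outside $X'$. So $\cR(g)$ is supported on $X'$ by Lemma \ref{lmsp}.1, and $A_f$ lies above $X'$.

Let $I$ be the ideal of $X'$. We claim that every irreducible component of $A_f$ is stable under translation by $da$ for all $a\in I$. The translations by $\lambda\,da$, $\lambda\in k$, form a connected group. So it is enough to show that the cycle $A_f$ is invariant, and this is a local question.

Take \'etale coordinates $u_i$ and write $a=\sum_ia_i\,\partial f/\partial u_i$. Let $M^\sharp\subset M'_O\times_OM'_O$ be defined by
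$${\rm pr}_2^*u_i={\rm pr}_1^*(u_i+\varepsilon a_i),$$
in a small neighborhood of a given point of the diagonal of the closed fiber. The two projections $M^\sharp\to M'_O$ are \'etale and agree on the closed fiber. By Taylor's formula, ${\rm pr}_2^*f={\rm pr}_1^*(f+\varepsilon a)+\varepsilon^2b$ for a function $b$ on $M^\sharp$. Therefore
$${\rm pr}_2^*\cF={\rm pr}_1^*\cF\otimes\cL\bigl(\tau({\rm pr}_1^*a+\varepsilon b)\bigr).$$
By Proposition \ref{prcc}.1 and 2, the cycle $A_f$ equals its translate by $-da$. This proves the claim.

By \'etale descent of cycles, it remains to show that two potentials $f,f'$ on the same $M'$ satisfy $A_f=A_{f'}$ near each closed point $x\in X'$. By Lemma \ref{lmloc}.2, there are two \'etale morphisms $\alpha,\beta\colon M''\to M'$, with $M''$ affine and with images containing $x$, such that $\alpha^*f'=\beta^*f$ and such that $\alpha$ and $\beta$ agree on $X''=\alpha^{-1}(X')=\beta^{-1}(X')$. Then $\alpha^*A_{f'}=\beta^*A_f$.

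The vector bundle automorphism $\gamma=d\beta\circ d\alpha^{-1}$ of $T^*M''\times_{M''}X''$ carries $\alpha^*A_f$ to $\beta^*A_f$. For a function $u$ on $M'$, the difference $\beta^*u-\alpha^*u$ vanishes on $X''$. So $\gamma$ moves each covector by the differential of an element of the ideal of $X''$. By the claim applied to the potential $\alpha^*f$, the automorphism $\gamma$ preserves every component of $\alpha^*A_f$. Hence $\alpha^*A_f=\beta^*A_f=\alpha^*A_{f'}$.
\end{proof}

For a potential $(M',f)$, the section $df$ defines a surjection $TM'|_{X'}\to I/I^2$. It embeds the normal cone $C_{X'/M'}$ in $T^*M'$.

\begin{thm}\label{thmC}
Let $X$ be a d-critical locus over $k$, embedded as a closed subscheme in a smooth scheme $M$ of dimension $N$.

{\rm 1.} There exist unique $N$-cycles $C_X$ and $CC_X$ on $T^*M$ lying above $X$ whose pull-backs to $T^*M'$ are $[C_{X'/M'}]$ and $CC\cP_f$ respectively, for every potential $(M',f)$.

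{\rm 2.} We have
\begin{equation}
[C_X]=[CC_X]\quad\text{in }CH_N(T^*M\times_MX).
\label{eqC}
\end{equation}
\end{thm}

\begin{proof}
Take finitely many potentials whose images cover $X$. Choose $\tau_1,\ldots,\tau_n$, with $n\geqq2$ and $\tau_n=\hbar^{-1}$, satisfying the conditions of Theorem \ref{thmch} for each of the sheaves $\cF=\cL(f/\hbar)[N]$.

By Proposition \ref{prcc}.2 and 3, the cycle $CC_{\tau_n}\cF$ is the graph of $-df$. Its limit $(CC_{\tau_n}\cF)^0$ is $[C_{X'/M'}]$, by the graph construction \cite[Remark 5.1.1]{Ful}. So (\ref{eqch}) shows that
$$CC_X=A_{\tau_1}^0,\qquad C_X=A_{\tau_{n-1}}^\infty$$
have the required pull-backs for the chosen potentials. These cycles are determined by those pull-backs, and any other potential may be added to the list. This proves 1.

The equalities $A_{\tau_i}^\infty=A_{\tau_{i+1}}^0$ for $1\leqq i<n-1$ hold on the covering by (\ref{eqch}), hence on $T^*M$. Now 2 follows from (\ref{eqrat}).
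\end{proof}

The cycle $C_X$ is that of the \emph{obstruction cone}. The \emph{virtual class} is its intersection with the $0$-section,
$$[X]^{\vir}=0^![C_X]\in CH_0(X).$$
Suppose that $X$ has a perfect obstruction theory with obstruction sheaf $\Omega^1_X$, and that these data are locally isomorphic to those given by the Hessians of the charts. Then $[X]^{\vir}$ is the virtual class of Behrend--Fantechi \cite{BF}. This is the description in \cite[Section 2]{Be}, which does not depend on the characteristic.

\begin{thm}\label{thmB}
Let $X$ be a projective d-critical locus over an algebraically closed field $k$ of characteristic $p>2$.

{\rm 1.} If $\cP$ is a complex on $X$ which is \'etale locally isomorphic to the sheaves $\cP_f$, then $\deg\,[X]^{\vir}=\chi(X,\cP)$.

{\rm 2.} Let $X=\coprod_jS_j$ be a finite partition into locally closed subsets, and for each $j$ let $(U_j,f_j)$ be a chart containing $S_j$. Then
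\begin{equation}
\deg\,[X]^{\vir}=\sum_j\chi_c(S_j,\cP_{f_j}).
\label{eqB}
\end{equation}
\end{thm}

We use two known results. The index formula \cite[Theorem 7.13]{Sa1} states that $\chi(M,\cG)=\deg0^![CC\cG]$ for a complex $\cG$ on a smooth projective scheme $M$.

The theorem of Saito--Yatagawa \cite[Theorem 0.1]{SY} states that two complexes on a smooth scheme with the same wild ramification have the same characteristic cycle. Its hypothesis compares the actions of elements of $p$-power order on the strata of a stratification. It is satisfied if, at every point $x$, the two stalks have the same class in the Grothendieck group of a pro-$p$ Sylow subgroup of the absolute Galois group of $k(x)$. Indeed, on a normal connected stratum where both complexes are lisse, such a subgroup at the generic point maps onto a $p$-Sylow subgroup of the finite monodromy group.

\begin{proof}[Proof of Theorem {\rm\ref{thmB}}]
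Let $i\colon X\to M$ be a closed immersion into a smooth projective scheme. By (\ref{eqC}) and the index formula, any complex $\cP$ on $X$ with $CC(i_*\cP)=CC_X$ satisfies $\deg\,[X]^{\vir}=\chi(X,\cP)$.

1. By Lemma \ref{lmloc}.3 at closed points, $i_*\cP$ is \'etale locally isomorphic to the sheaves $\cP_f$ of potentials. Hence $CC(i_*\cP)=CC_X$.

2. Let $\cP$ be the direct sum of the extensions by zero of the complexes $\cP_{f_j}|_{S_j}$. Its Euler characteristic is the right hand side of (\ref{eqB}). Let $(U,f)$ be a chart, defined on an open subscheme $V\subset X$. For a point $x\in V$, let $L$ be the fixed field of a pro-$p$ Sylow subgroup of the absolute Galois group of $k(x)$. It has no quadratic extension since $p\neq2$. By Lemma \ref{lmloc}.3, the pull-backs of $\cP$ and $\cP_f$ to $\Spec L$ are isomorphic.

Thus $i_*\cP$ and $i_*\cP_f$ have the same wild ramification on $M\smallsetminus(X\smallsetminus V)$, and so the same characteristic cycle there. As in 1, the latter is the restriction of $CC_X$. Hence $CC(i_*\cP)=CC_X$.
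\end{proof}

In particular, the right hand side of (\ref{eqB}) is independent of $\Lambda$ and of the additive character. By Lemma \ref{lmloc}.3 and (\ref{eqsp}), the function
$$\nu(x)=\chi(\cP_{f,x})=(-1)^{\dim U-1}\dimtot\phi_x(\Lambda,f)$$
on $X(k)$ does not depend on the chart. It is given by the Milnor fiber formula for Behrend's function, with a Swan conductor added.

\begin{cor}\label{cortame}
In Theorem {\rm\ref{thmB}.2}, assume that each $S_j$ is connected and that the cohomology sheaves of $\cP_{f_j}|_{S_j}$ are lisse, with monodromy groups of order prime to $p$. Then $\nu$ takes a constant value $\nu_j$ on $S_j$, and
$$\deg\,[X]^{\vir}=\sum_j\nu_j\cdot\chi_c(S_j).$$
\end{cor}

\begin{proof}
In the proof of Theorem \ref{thmB}.2, replace each $\cP_{f_j}|_{S_j}$ by a constant complex of rank $\nu_j$. This does not change the wild ramification.
\end{proof}

The following example shows that the function $f$ cannot be forgotten, and that (\ref{eqC}) is in general not an equality of cycles.

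\begin{ex}\label{ex}
Let $n\geqq1$ and let $U$ be the total space of ${\cal O}(-n)$ on $\PP^1$, with $0$-section $D$. Sections $g_0$ of ${\cal O}(pn)$ and $g_1$ of ${\cal O}((p+1)n)$ define a function $f$ on $U$. In a base coordinate $y$ and a fiber coordinate $x$, we have
$$f=x^p\bigl(g_0(y)+xg_1(y)\bigr),\qquad
df=x^p\bigl(dg_0+g_1\,dx+x\,dg_1\bigr).$$
Here $dg_0$ is a well-defined section of $\Omega^1_{\PP^1}(pn)$. Choose $g_0$ with $dg_0\neq0$, and choose $g_1$ with no zero in common with $dg_0$. Near $D$, the critical locus of $f$ is then the projective scheme $X_n=pD$.

The obstruction cone is $p$ times a line subbundle of $T^*U|_D$ isomorphic to ${\cal O}(pD)|_D$. Since $D^2=-n$ and $K_U\cdot D=n-2$, we obtain
$$\deg\,[X_n]^{\vir}=p\,(K_U\cdot D-pD^2)=p\,(pn+n-2).$$
On the other hand, every closed point of every $X_n$ has a neighborhood isomorphic to $\A^1\times\Spec k[x]/(x^p)$, with the point at the origin. A weight depending only on the \'etale local structure of the scheme is therefore a constant independent of $n$. So is the weighted Euler characteristic, which equals $-2p$ for Behrend's function. Hence no such weight gives the virtual count for all $n$.

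At a point of $D$ where neither $g_0$ nor $dg_0$ vanishes, the functions $x$ and $u=g_0+xg_1$ are \'etale coordinates, $u$ is a unit, and $f=x^pu$. There the cone is spanned by $du$ and is not Lagrangian. Moreover, $f$ factors through the finite radicial morphism $(x,u)\mapsto(x^p,u)$ followed by a smooth function, so $\cP_f=0$ near this point by Lemma \ref{lmsp}.1. Thus $C_{X_n}$ lies above the whole curve $D$, while $CC_{X_n}$ is a sum of fibers of the cotangent bundle. By Theorem \ref{thmB}, the sheaf $\cP_f$ is a skyscraper sheaf of total dimension $p(pn+n-2)$.
\end{ex}

\end{document}
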